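# Optimal character bounds for symmetric groups and the mixing of every conjugacy class

Claude

*Autonomous unpublished manuscript*

**Abstract.** For σ ∈ Sₙ let θ(σ) be the least exponent such that |χ(σ)| ≤ χ(1)^θ for every irreducible character χ. We determine n^θ(σ) up to an absolute constant factor for every permutation, and we determine it exactly when fixed points dominate. This sharpens the Larsen–Shalev bound and proves conjectures of Teyssier and of Olesker-Taylor, Teyssier and Thévenin. We deduce the asymptotic distance to uniformity of the random walk generated by an arbitrary conjugacy class, at every time t ≥ 3, and prove the Teyssier–Thévenin conjecture on mixing in two steps. We also show that the Vershik–Kerov asymptotic formula for characters has a counterpart that holds as an inequality for all diagrams and all permutations.

## 1. Introduction

### 1.1. Notation

For $\lambda\vdash n$, let $\chi^\lambda$ be the irreducible character of $S_n$ and $d_\lambda$ its degree. Let $d_{\lambda/\mu}$ be the number of standard tableaux of shape $\lambda/\mu$. If $\lambda$ has $\delta$ diagonal boxes, put, for $1\le j\le\delta$,
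$$a_j=\lambda_j-j+1,\quad b_j=\lambda'_j-j,\quad h_j=a_j+b_j,\quad A_j=\frac{a_j-\frac12}{n},\quad B_j=\frac{b_j+\frac12}{n}.$$
Thus $nA_j,nB_j$ are the modified Frobenius coordinates, and the $h_j$ are the diagonal hook lengths.

Let $f_i$ be the number of $i$-cycles of $\sigma\in S_n$. Put $f=f_1$, $k=n-f$, $|\sigma|=\sum_i(i-1)f_i$, and
$$M=\max_{i\ge1}f_i^{1/i},\qquad G=\max_{i\ge2}f_i^{1/i}.$$
For $\sigma\neq1$ we have $1\le G\le\sqrt n$. The *character exponent* of $\sigma$ is
$$\theta(\sigma)=\min\{\theta\ge0:\ |\chi^\lambda(\sigma)|\le d_\lambda^{\,\theta}\text{ for all }\lambda\vdash n\}.$$
Unless stated otherwise, $c$ and $C$ denote positive absolute constants.

### 1.2. Previous results

The theory of Frobenius–Schur functions of Olshanski, Regev and Vershik [ORV] grew out of the Vershik–Kerov formula ([VK], [ORV, (0.1′)]):
$$\frac{\chi^\lambda(\sigma)}{d_\lambda}=\prod_{i\ge2}\Big(\sum_j\big(A_j^i+(-1)^{i-1}B_j^i\big)\Big)^{f_i}+O_k(1/n).\tag{1}$$
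This describes characters on permutations of bounded support. Most applications need estimates that are uniform in both $\lambda$ and $\sigma$, and there are two lines of such results.

**Bounds in terms of the degree.** Larsen and Shalev [LS] proved $\theta(\sigma)\le E(\sigma)+o(1)$. Here $E(\sigma)=\sum_i e_i/i$, where $n^{e_1+\dots+e_i}=\max(1,\sum_{j\le i}jf_j)$. Teyssier and Thévenin [TT] reduced the error to $O(1/\log n)$. Olesker-Taylor, Teyssier and Thévenin [OTT] proved $\theta(\sigma)\le\log f/\log n$ for $f\ge\varepsilon n$ and $n\ge n_0(\varepsilon)$.

These bounds govern random walks generated by conjugacy classes. Cutoff is known for transpositions [DS], for cycles of length $o(n)$ [Hou], for classes with $k=o(n)$ [BS], for classes with $f\ge\varepsilon n$ [OTT], and for classes with $f=o(n)$ whose shortest nontrivial cycle has length tending to infinity [TT]. The limit profile is known for $f\ge\varepsilon n$ [T1, T2]. These papers leave three conjectures.

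* **(I)** The sharp uniform exponent is $\log M/\log n$, with an error too small to affect mixing times [T2, §2.1]. A bound with this exponent is proved there for bounded $n-\lambda_1$.
* **(II)** The bound $\theta(\sigma)\le \log f/\log n$, and cutoff at time $\log n/\log(n/f)$ in total variation and in $L^2$, hold whenever $f/\sqrt n\to\infty$ [OTT, §1.1].
* **(III)** A class mixes in two steps if and only if $f_1=o(\sqrt n)$ and $f_2=o(n)$ [TT, §1.3]. This is proved there for $f_1=0$.

**Bounds in terms of the shape.** Roichman [R] found absolute constants $b>0$ and $q_0<1$ such that, for $n>4$,
$$|\chi^\lambda(\sigma)|/d_\lambda\le\max(\lambda_1/n,\ \lambda_1'/n,\ q_0)^{bk}.\tag{2}$$
Féray and Śniady [FS] proved the bound $(C\max(h_1,|\sigma|)/n)^{|\sigma|}$. Teyssier [T3] recently proved the bound $(5\delta h_1^2/n^2)^{|\sigma|}$, which settles the Moore–Russell conjecture on balanced diagrams.

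### 1.3. New results

**Theorem 1.** There is an absolute constant $C_1$ such that, for all $n\ge2$ and all $\sigma\in S_n$,
$$\tfrac12M\le n^{\theta(\sigma)}\le C_1M.$$

Thus $\theta(\sigma)=\log M/\log n+O(1/\log n)$ for every permutation. One always has $\log M/\log n\le E(\sigma)$, and the gap can be large. For an involution with about $\sqrt n$ fixed points, the two sides tend to $1/2$ and $3/4$.

**Theorem 2.** There is an absolute constant $C_2$ such that, if $\sigma\ne1$ and $f\ge C_2G$, then
$$\theta(\sigma)=\frac{\log(f-1)}{\log(n-1)}\le\frac{\log f}{\log n}.$$

In particular, the standard representation is exactly extremal whenever $f\ge C_2\sqrt n$.

Let $\pi_t$ be a product of $t$ independent uniform conjugates of $\sigma\ne1$. Let $\rho$ be its density with respect to the uniform probability measure on the coset $\sigma^t\mathrm{Alt}_n$. With norms taken for that measure, put
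$$\Delta(\sigma,t)=\tfrac12\|\rho-1\|_1,\qquad \Delta_2(\sigma,t)=\|\rho-1\|_2,\qquad y=n(f/n)^t.$$
Let $D(y)$ be the total variation distance between the Poisson laws of means $1+y$ and $1$, with $D(\infty)=1$.

**Theorem 3.** Let $n\to\infty$, with $\sigma\neq1$ and $t$ depending arbitrarily on $n$.

(a) Suppose that $t\ge3$, or that $t=2$ and either $f_2=o(n)$ or $f/\sqrt n\to\infty$. If $y\to y_\infty\in[0,\infty]$, then
$$\Delta(\sigma,t)\to D(y_\infty),\qquad \Delta_2(\sigma,t)^2\to e^{y_\infty^2}-1 .$$
In particular,
$$\sup_{\sigma\ne1,\ t\ge3}\big|\Delta(\sigma,t)-D\big(n(f/n)^t\big)\big|\longrightarrow0 .$$

(b) $\Delta(\sigma,2)\to0$ if and only if $f_1=o(\sqrt n)$ and $f_2=o(n)$.

Theorems 1–3 prove (I), (II) and (III). In the remaining regime, where $t=2$, $f=O(\sqrt n)$ and $f_2\asymp n$, part (b) shows that the walk has not mixed. We do not compute the limiting distance there.

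The last theorem is a uniform counterpart of (1).

**Theorem 4.** For all $\lambda\vdash n$ and $\sigma\in S_n$,
$$\frac{|\chi^\lambda(\sigma)|}{d_\lambda}\le16^k\prod_{i\ge2}\Big(\sum_j(A_j^i+B_j^i)\Big)^{f_i}
\qquad\text{and}\qquad
\frac{|\chi^\lambda(\sigma)|}{d_\lambda}\le\Big(\frac{120\,h_1}{n}\Big)^{|\sigma|}.$$

When all cycles have odd length, the product in the first bound is exactly the main term of (1). The second bound removes the term $|\sigma|$ from the maximum in the bound of [FS]. At the cost of a larger constant, it also removes from the bound of [T3] the factor $\delta h_1/n\geq 1$, which can be of order $\sqrt n$.

### 1.4. Methods and credit

Theorem 1 rests on an inequality with one free parameter for each Frobenius coordinate (Lemma 1). Running the Murnaghan–Nakayama rule in Frobenius coordinates goes back to [LS]. Lemma 2 is a variant of the virtual degree estimate of [TT].

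In §3.3 we follow [OTT] in restricting to the support of $\sigma$ and separating the long rows and columns from the rest of the diagram. The passage from characters to the Poisson profile follows [T1].

Theorem 4 replaces the Gaussian matrix of [FS] by a matrix of bounded anticommuting operators, as in the Euclidean Fermi fields of [OS].

Beyond textbook facts, we use (1), (2), Hoeffding's comparison theorem, and two formulas from [ORV] and [FS] that are stated where they are needed.

## 2. Proof of Theorem 1

The *coordinates* of $\lambda$ are the nonzero numbers among the $a_j$ and $b_j$. List them with multiplicity as $z_1,\dots,z_N$, with $z_1=\lambda_1$. They sum to $n$, and each value occurs at most twice.

**Lemma 1.** For all $x_1,\dots,x_N>0$,
$$|\chi^\lambda(\sigma)|\le\frac{\prod_{i\ge1}(x_1^i+\dots+x_N^i)^{f_i}}{x_1^{z_1}\cdots x_N^{z_N}}.$$

*Proof.* Let $\mu$ be a partition with at most $N$ coordinates. Assign distinct variables $x_j$ to its coordinates, and form the monomial having the coordinates as exponents. Let $w(\mu)$ be the largest value obtainable in this way, with $w(\varnothing)=1$. We claim that, for every $\ell\ge1$,
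$$\sum_\xi\frac{w(\mu)}{w(\mu\setminus\xi)}\le x_1^\ell+\dots+x_N^\ell,\tag{3}$$
where $\xi$ runs over the removable rim hooks of length $\ell$.

Put beads at the integers $\mu_i-i+1$, $i\ge1$. The positive beads are at the positions $a_j(\mu)$, and the nonpositive vacancies are at the positions $-b_j(\mu)$. Removing $\xi$ moves a bead from some position $v$ to a vacancy $v-\ell$. There are three cases.

* If $v>\ell$, the coordinate $a=v$ decreases by $\ell$.
* If $v\le0$, the coordinate $b=\ell-v$ decreases by $\ell$.
* If $0<v\le\ell$, the numbers $a=v$ and $b=\ell-v$ are both deleted.

Thus each rim hook changes one or two coordinates, by a total of $\ell$, and the number of coordinates does not increase. Different rim hooks change disjoint sets of coordinates, because a changed coordinate determines $v$.

Fix an optimal assignment for $\mu$, and let $\mu\setminus\xi$ inherit it. Then $w(\mu)\le x_{j(\xi)}^\ell w(\mu\setminus\xi)$, where $x_{j(\xi)}$ is the largest variable assigned to a changed coordinate. The indices $j(\xi)$ are distinct, which proves (3).

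The Murnaghan–Nakayama rule, (3), and induction on the number of cycles give
$$w(\lambda)|\chi^\lambda(\sigma)|\le\prod_i\Big(\sum_jx_j^i\Big)^{f_i}.$$
Since $w(\lambda)\ge\prod_j x_j^{z_j}$, the lemma follows. ∎

The *level* of $\lambda$ is $r=n-\max(\lambda_1,\lambda_1')$. Transposition preserves $|\chi^\lambda|$, so in the rest of §2 and in §3 we assume $\lambda_1\ge\lambda_1'$ and $r\ge1$. Put
$$L=\frac{\log d_\lambda}{\log n},\qquad H=\sum_jz_j\log\frac n{z_j},\qquad\Lambda=\frac H{\log n}.$$
We write $n^{\downarrow m}=n(n-1)\cdots(n-m+1)$, and use $n^{\downarrow m}\ge(n/e)^m$ for $m\le n$.

**Lemma 2.** For $n$ larger than an absolute constant,
$$\frac{c\,r}{\log(r+1)}\le\Lambda\le\Big(1+\frac C{\log n}\Big)L.$$

*Proof.* The coordinates other than $z_1$ sum to $r$, and each is at most $\min(r,n/2)$. Hence $H\ge r\max(\log(n/r),\log2)$. So $\Lambda\ge r/10$ if $r\le n^{0.9}$, and $\Lambda\ge r\log2/\log n$ always. This gives the lower bound.

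For the upper bound it suffices to prove $H-\log d_\lambda\le C\Lambda$. We use the hook length formula. Every box of the $i$th diagonal hook has hook length at most $h_i$, so the product of their hook lengths is at most
$$h_i^{h_i}\le2^{h_i}a_i^{a_i}b_i^{b_i}.\tag{4}$$

*Suppose $r\le n^{0.9}$.* The product of the hook lengths in the first row is
$$\lambda_1!\prod_{j\le\lambda_1}\Big(1+\frac{\lambda'_j-1}{\lambda_1-j+1}\Big)\le\lambda_1!\,e^{n-\lambda_1}.\tag{5}$$
Likewise, the rest of the first column contributes at most $b_1!\,e^r$. Using (4) for $i\ge2$, we get
$$d_\lambda\ge n^{\downarrow r}(2e^2)^{-r}\prod_{j\ge2}z_j^{-z_j}\ge(2e^3)^{-r}\prod_{j\ge2}(n/z_j)^{z_j}.$$
Since $z_1\log(n/z_1)\le r$, it follows that $H-\log d_\lambda\le5r\le50\Lambda$.

*Suppose $r>n^{0.9}$.* As $\lambda'_j\le n/j$, the hook lengths of the boxes $(i,j)$ with $i\le j\le\lambda_i$ have product at most
$$a_i!\prod_{j\le\lambda_i}\Big(1+\frac{n/j}{\lambda_i-j+1}\Big)\le(a_i/e)^{a_i}e^{O(\sqrt n\log n)}.$$
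To see the inequality, bound each factor with $j\le\sqrt n$ by $n+1$, and each other factor by $\exp(\sqrt n/(\lambda_i-j+1))$. The same estimate, with $b_i$ in place of $a_i$, holds for the boxes below the diagonal in column $i$.

Use these estimates for $i\le n^{1/4}$, and use (4) for $i>n^{1/4}$. The latter hooks satisfy $h_i\le n/i\le n^{3/4}$, so their total size $m$ is at most $4\Lambda$. With $n!\ge(n/e)^n$ we obtain
$$H-\log d_\lambda\le(1+\log2)m+O(n^{3/4}\log n)=O(\Lambda).\qquad∎$$

**Lemma 3.** Let $F\ge1$ and $u_i=1-i\log F/\log n$. Define $\Xi(u)=\sum_jz_j(z_j^{-u}-n^{-u})$. Then
$$\log|\chi^\lambda(\sigma)|\le\Lambda\log F+\sum_{i\ge1}\frac{f_i}{F^i}\,\Xi(u_i).\tag{6}$$
Moreover, $\Xi(u)\le\Lambda$ for every real $u$, and
$$\Xi(u)\le2\sqrt r+\tfrac43\,r^{-u/4}\Lambda\qquad(u>0).\tag{7}$$

*Proof.* Apply Lemma 1 with $x_j=(z_j/n)^{\log F/\log n}$. The denominator is $F^{-\Lambda}$, and
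$$\log\sum_jx_j^i\le\sum_j(z_j/n)^{1-u_i}-1=F^{-i}\,\Xi(u_i).$$
This proves (6).

For $u\le0$ we have $\Xi(u)\le0$. Let $u>0$ and $1\le z_0<n$. Convexity of $s\mapsto e^{-us}$ gives
$$z^{-u}-n^{-u}\le z_0^{-u}\,\frac{\log(n/z)}{\log(n/z_0)}\qquad(z_0\le z\le n).$$
Taking $z_0=1$ gives $\Xi(u)\le\Lambda$. Taking $z_0=r^{1/4}$ gives (7), because the coordinates smaller than $z_0$ sum to at most $z_0(z_0+1)\le2\sqrt r$. ∎

**Proof of Theorem 1.** For the upper bound we may assume that $n$ is large, since $\theta\le1\le M$. Take $F=2M$ in (6), so that $\sum_if_iF^{-i}\le1$. By Lemma 2 and $M\le n$,
$$\log|\chi^\lambda(\sigma)|\le\Lambda\log(2eM)\le L\log(C_1M).$$
This says that $n^{\theta(\sigma)}\le C_1M$.

For the lower bound put $K=n^{\theta(\sigma)}\ge1$. The $j$th exterior power of the standard representation is irreducible or zero, and has degree at most $n^j$. So the trace $\epsilon_j$ of $\sigma$ on it satisfies $|\epsilon_j|\le K^j$. Newton's identities give
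$$\sum_{i\ge1}(\operatorname{fix}(\sigma^i)-1)\frac{s^i}i=-\log\Big(1+\sum_{j\ge1}\epsilon_j(-s)^j\Big).$$
The right side is dominated coefficientwise by
$$-\log\Big(1-\frac{Ks}{1-Ks}\Big)=\sum_{i\ge1}(2^i-1)K^i\frac{s^i}i .$$
Hence $f_i\le\operatorname{fix}(\sigma^i)\le(2K)^i$ for all $i$, and $M\le2K$. ∎

## 3. Proof of Theorem 2

In this section we consider a sequence of permutations, with $n\to\infty$, such that
$$\sigma\ne1,\qquad f/G\to\infty.\tag{$*$}$$
Put $U=\log(n/f)$, so that $k/n\le U\le\log n$.

**Proposition 4.** Assume $(*)$, and let $\lambda\vdash n$ be any sequence of partitions of level $r\ge2$. Define $g\in(-\infty,\infty]$ by
$$\frac{|\chi^\lambda(\sigma)|}{d_\lambda}=\exp\Big(-UL\Big(1+\frac g{\log n}\Big)\Big).$$
Then $\liminf g>0$. If $r\to\infty$, then $g\to\infty$.

It suffices to show that every subsequence has a further subsequence on which the conclusion holds. We may therefore assume that one of the following cases holds.

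* **A.** Either $r$ is bounded, or $f\ge n^{0.9}$ and $r\le n^{0.4}$.
* **B.** Either $r\to\infty$ and $f\le n^{0.9}$, or $r\ge n^{0.4}$ and $f=o(n)$.
* **C.** $r\ge n^{0.4}$ and $f\ge\varepsilon_0n$ for a fixed $\varepsilon_0\in(0,1)$.

### 3.1. Case A

For $\mu\vdash r$ write $\mu[n]=(n-r,\mu_1,\mu_2,\dots)$. Expanding the Jacobi–Trudi determinant along its first row, and using the formula for an induced character, gives
$$\chi^{\mu[n]}(\sigma)=\sum_{j=0}^r(-1)^j\sum_{\substack{\sigma I=I\\|I|=r-j}}\chi^{\mu/(1^j)}(\sigma|_I),\tag{8}$$
where $I$ runs over subsets of $\{1,\dots,n\}$. The Frobenius degree formula gives, for integers $x\ge2r$,
$$d_{\mu[x]}=\frac{d_\mu}{r!}\prod_{i=1}^r(x-l_i),\qquad l_i=\mu_i+r-i\in[0,2r).\tag{9}$$

Suppose $f\ge2r$ and $4r^2\le n$, which holds eventually in Case A. Put $\Sigma=\sum_{i\ge2}f_i(r/f)^i$. We claim that
$$\Big|\frac{\chi^{\mu[n]}(\sigma)}{d_{\mu[n]}}-\prod_{i=1}^r\frac{f-l_i}{n-l_i}\Big|\le4\Big(\frac fn\Big)^r(e^\Sigma-1).\tag{10}$$

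In (8), the sets $I$ consisting of fixed points contribute $d_{\mu[f]}$. Every other set contributes at most $d_\mu$ in absolute value. An invariant set of $m\le r$ moved points can be extended by fixed points to a set of size at most $r$ in
$$\sum_{j\le r-m}\binom fj\le\frac{2f^{r-m}}{(r-m)!}\le\frac{2f^r}{r!}\Big(\frac rf\Big)^m$$
ways. The sum of $(r/f)^m$ over all nonempty invariant sets of moved points is $\prod_{i\ge2}(1+(r/f)^i)^{f_i}-1\le e^\Sigma-1$. Finally, $d_{\mu[n]}\ge d_\mu n^r/(2\,r!)$ by (9). This proves (10).

In Case A we have
$$\Sigma=o(rU/\log n).\tag{11}$$
Indeed, if $f\ge n^{0.9}$, then $\Sigma\le kr^2/f^2\le rUn^{-0.4}$. Otherwise $r$ is bounded, $U\ge0.1\log n$, and $\Sigma\le\sum_{i\ge2}(rG/f)^i\to0$.

The product in (10) lies between $0$ and $(f/n)^r$, so $|\chi^\lambda(\sigma)|/d_\lambda\le e^{-rU+4\Sigma}$. Also $d_\lambda\le n^r/\sqrt{r!}\le n^rr^{-r/4}$, so $r-L\ge r\log r/(4\log n)$. By (11) and $L\le r$,
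$$g\ge\tfrac14\log r-o(1).$$
This settles Case A.

We record one more consequence, which for $f/\sqrt n\to\infty$ is in [T2]. For fixed $\mu\vdash r$, the product in (10) equals $(f/n)^r(1+O(k/(nf)))$. We have $k/(nf)\le\min(U,1)/f=o(U/\log n)$, by the same division into $f\ge n^{0.9}$ and $f<n^{0.9}$. Hence, under $(*)$,
$$\frac{\chi^{\mu[n]}(\sigma)}{d_{\mu[n]}}=\exp\big(-rU+o(U/\log n)\big)\qquad(\mu\text{ fixed}).\tag{12}$$

### 3.2. Case B

Fix a large constant $K$, and apply Lemma 3 with $F=f/K$. Eventually $F\ge2G$, so the terms with $i\ge2$ in (6) sum to at most $\Lambda/2$.

We have $u_1\ge U/\log n$, so $u_1\log r\to\infty$ under either alternative of Case B. By (7) and Lemma 2, the term with $i=1$ is $K\,\Xi(u_1)=o(\Lambda)$. Thus eventually
$$\log|\chi^\lambda(\sigma)|\le\Lambda(\log F+1)\le L(\log f-\log K+C),$$
with $C$ independent of $K$. It follows that $gU/\log n\ge\log K-C$. Since $U\le\log n$ and $K$ is arbitrary, $g\to\infty$.

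### 3.3. Case C

We need a lemma about diagrams without long rows or columns.

**Lemma 5.** For every $\eta\in(0,1)$ there are $\varepsilon>0$ and $C_\eta$ with the following property. Let all rows and columns of $Z\vdash m$ have length at most $\varepsilon m$, and let $0\le x\le m$. If $\nu$ is the shape formed by the entries $1,\dots,x$ of a uniform standard tableau of shape $Z$, then
$$\mathbb E\,d_\nu^{-1/3}\le C_\eta\eta^x.$$

*Proof.* Let $x_i,y_i$ be the modified Frobenius coordinates of $Z$. They sum to $m$. By [ORV, Theorem 2.1 and (2.3)], the values $Fh_\ell=m^{\downarrow\ell}d_{Z/(\ell)}/d_Z\ge0$ of the one-row Frobenius–Schur functions satisfy
$$1+\sum_{\ell\ge1}\frac{Fh_\ell}{(u-\frac12)(u-\frac32)\cdots(u-\ell+\frac12)}=\prod_i\frac{1+y_i/u}{1-x_i/u}$$
as power series in $1/u$. Every term on the left has nonnegative coefficients, so $Fh_\ell$ is at most the coefficient of $u^{-\ell}$ on the right. At $u=2\varepsilon m$ the right side is at most $e^{1/\varepsilon}$. Therefore
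$$d_{Z/(\ell)}/d_Z\le e^{1/\varepsilon}(2e\varepsilon)^\ell .$$

We may assume $x\ge1$. Put $\tau=\eta^3/(2e)$ and $\ell=\lceil\tau x\rceil$. If $\nu_1,\nu'_1<\ell$, then $d_\nu\ge x!/(2\tau x)^x\ge\eta^{-3x}$.

If $\nu_1\ge\ell$, then $d_\nu\le\binom x\ell d_{\nu/(\ell)}$. Hence
$$\mathbb P(\nu_1\ge\ell)=\sum_{\nu\vdash x,\ \nu_1\ge\ell}\frac{d_\nu d_{Z/\nu}}{d_Z}\le2^x\,\frac{d_{Z/(\ell)}}{d_Z}\le e^{1/\varepsilon}\eta^x,$$
provided $\varepsilon$ is so small that $2(2e\varepsilon)^\tau\le\eta$. The same bound holds for $\mathbb P(\nu_1'\ge\ell)$ by transposition. Take $C_\eta=1+2e^{1/\varepsilon}$. ∎

In Case C we have $k/n\le U\le k/(\varepsilon_0n)$. We will prove that eventually
$$|\chi^\lambda(\sigma)|/d_\lambda\le e^{-1.1\,UL},\tag{13}$$
which gives $g\ge0.1\log n$.

Pass to a subsequence on which $\lambda_i/n\to\alpha_i$ and $\lambda'_i/n\to\beta_i$ for every $i$, and on which $k$ is constant or tends to infinity. Put $\gamma=1-\sum_i(\alpha_i+\beta_i)\ge0$. Implied constants in this subsection may depend on the sequence.

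**Step 1: bounds on $L$.** From $d_\lambda\le\binom nr\sqrt{r!}$ and $r\ge n^{0.4}$ we get
$$L\le(0.8+o(1))r.\tag{14}$$

For fixed $p,q\ge0$, let $Y$ be the union of the first $p$ rows and the first $q$ columns of $\lambda$. Let $Z=\lambda\setminus Y$, viewed as a Young diagram, and let $m=|Z|$. A standard tableau of shape $\lambda$ is determined by assigning each entry to one of these rows or columns or to $Z$, and giving the relative order within $Z$. Thus $d_\lambda\le(p+q+1)^n\sqrt{m!}$, and
$$L\le m/2+o(n).\tag{15}$$
Since $p$ and $q$ are arbitrary, $L\le(\gamma/2+o(1))n$.

If $\alpha_1<1$ and $\gamma=0$, then $UL=o(k)$, and (13) follows from (2). It remains to treat the cases $\alpha_1=1$, that is $r=o(n)$, and $\gamma>0$.

**Step 2: constant $k$.** Here $U\sim k/n$. By (1),
$$|\chi^\lambda(\sigma)|/d_\lambda\le Q^{k/2}+O(1/n),\qquad Q=\sum_j(A_j^2+B_j^2).$$

If $r=o(n)$, then $Q\le A_1^2+(1-A_1)^2=1-(2+o(1))r/n$. The ratio is then at most $e^{-(1+o(1))Ur}$, and (14) gives (13).

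If $\gamma>0$, then $Q\to\sum_j(\alpha_j^2+\beta_j^2)\le(1-\gamma)^2$, by dominated convergence and $A_j,B_j\le1/j$. The ratio is at most $e^{-k\gamma}+o(1)$, while $UL\le k\gamma/2+o(1)$. Again (13) holds.

**Step 3: a reduction when $k\to\infty$.** Let $T$ be a uniform standard tableau of shape $\lambda$, and let $\kappa$ be the shape formed by its entries $1,\dots,k$. Let $\sigma^*\in S_k$ be the restriction of $\sigma$ to its support. The branching rule gives
$$\chi^\lambda(\sigma)/d_\lambda=\mathbb E\big[\chi^\kappa(\sigma^*)/d_\kappa\big].$$
Since $M(\sigma^*)\le\sqrt k$, Theorem 1 gives $\theta(\sigma^*)\le2/3$ eventually. Hence
$$|\chi^\lambda(\sigma)|/d_\lambda\le\mathbb E\,d_\kappa^{-1/3}.\tag{16}$$

Let $S$ be the set of entries of $T$ lying in $Z$, and let $T_Z$ be the standard tableau of shape $Z$ recording their relative order. Each value of $(S,T_Z)$ has probability at most $d_Y/d_\lambda$. So the law of $(S,T_Z)$ is at most $R$ times the law $\mathbb P'$ under which $S$ and $T_Z$ are independent and uniform, where
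$$R=\binom nm\frac{d_Yd_Z}{d_\lambda}.$$

By the hook length formula, $R$ is the product, over the boxes of $Y$, of the hook length in $\lambda$ divided by the hook length in $Y$. In a row $i\le p$, the differences between these hook lengths sum to at most $m$. They occur only at boxes whose hook length in $Y$ exceeds $\lambda_i-\lambda_{p+1}$. The same holds for columns, so
$$\log R\le\sum_{i\le p}\frac m{\lambda_i-\lambda_{p+1}}+\sum_{j\le q}\frac m{\lambda'_j-\lambda'_{q+1}}.\tag{17}$$

Put $X=|S\cap\{1,\dots,k\}|$ and $\eta=\varepsilon_0/20$. Under $\mathbb P'$ the variable $X$ is hypergeometric. By Hoeffding [Hoe, Theorem 4], the mean of a convex function of $X$ is at most its mean under the binomial law with parameters $m$ and $k/n$. Thus
$$\mathbb E'\eta^X\le\Big(\frac fn\Big)^m\Big(1+\frac{\eta k}f\Big)^m\le e^{-0.95\,Um}.\tag{18}$$

**Step 4: $k\to\infty$ and $r=o(n)$.** Take $p=1$ and $q=0$. Then $m=r$, and $\log R=O(r/n)$ by (17).

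The diagram $\kappa$ has $X$ boxes below its first row. The estimate (5) holds for every diagram, and gives $d_\kappa\ge\binom kXe^{-X}$. Consequently $d_\kappa^{-1/3}\le\eta^X$ whenever $X\le\tau k$, where now $\tau=\eta^3/e$.

A union bound gives
$$\mathbb P'(X>\tau k)\le2^k(r/n)^{\tau k}\le(r/n)\,e^{-Ur}$$
eventually, because $k\to\infty$, $r/n\to0$ and $Ur=o(k)$. By (16) and (18),
$$|\chi^\lambda(\sigma)|/d_\lambda\le e^{-0.95\,Ur+O(r/n)}\le e^{-0.9\,Ur},$$
where we used $r/n\le Ur/k$. Together with (14), this proves (13).

**Step 5: $k\to\infty$ and $\gamma>0$.** Take $\varepsilon$ from Lemma 5. Let $p$ and $q$ be the numbers of $\alpha_i$ and of $\beta_j$, respectively, that exceed $\varepsilon\gamma/2$. Then $R=O(1)$ by (17), and $m\ge(\gamma-o(1))n$. Eventually all rows and columns of $Z$ have length at most $\varepsilon m$.

Let $\nu$ be the shape formed by the entries $1,\dots,X$ of $T_Z$. It is obtained from $\kappa$ by deleting the first $p$ rows and $q$ columns, so $\nu\subseteq\kappa$ and $d_\nu\le d_\kappa$. By (16), Lemma 5 and (18),
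$$|\chi^\lambda(\sigma)|/d_\lambda\le R\,\mathbb E'd_\nu^{-1/3}\le RC_\eta e^{-0.95\,Um}\le e^{-0.9\,Um}$$
eventually, since $Um\to\infty$. Together with (15), this proves (13) and completes the proof of Proposition 4. ∎

### 3.4. Conclusion

Put $\theta_0=\log(f-1)/\log(n-1)$. We have $\theta_0\le\log f/\log n$, because $\log(x-1)/\log x$ is increasing. At levels $0$ and $1$ we have $|\chi^\lambda(\sigma)|=d_\lambda^{\theta_0}$.

If Theorem 2 were false, there would therefore be a sequence satisfying $(*)$, and partitions of level at least $2$, with $|\chi^\lambda(\sigma)|>d_\lambda^{\theta_0}$. By (12) with $\mu=(1)$,
$$(1-\theta_0)\log n=U+o(U/\log n).$$
This forces $\limsup g\le0$, contradicting Proposition 4. ∎

## 4. Proof of Theorem 3

Put $\Gamma_\lambda=\mathbb E\chi^\lambda(\pi_t)=d_\lambda(\chi^\lambda(\sigma)/d_\lambda)^t$. Fourier inversion gives $\rho=\frac12\sum_\lambda\Gamma_\lambda\chi^\lambda$. The terms for $\lambda$ and $\lambda'$ agree on the coset $\sigma^t\mathrm{Alt}_n$ and cancel outside it. So for fixed $r_0\ge0$ and large $n$, orthogonality gives
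$$\Big\|\rho-\sum_{|\mu|\le r_0}\Gamma_{\mu[n]}\chi^{\mu[n]}\Big\|_2^2=\frac12\sum_{\text{level}(\lambda)>r_0}\Gamma_\lambda^2.\tag{19}$$

There are at most $2e^{3\sqrt r}$ partitions of level $r$. By Lemma 2, for $0\le w<1$ and large $n$,
$$\sum_{\text{level}(\lambda)>r_0}w^{2L}\le\sum_{r>r_0}2e^{3\sqrt r}\,w^{cr/\log(r+1)}.\tag{20}$$
The right side tends to $0$ as $r_0\to\infty$ with $w$ fixed. It also tends to $0$ as $w\to0$ with $r_0=0$.

Finally, by the definition of $\theta$,
$$|\Gamma_\lambda|\le w_0^{\,L},\qquad w_0=n\big(n^{\theta(\sigma)}/n\big)^t.\tag{21}$$

### Part (a) when $y_\infty=0$

By (19)–(21), it suffices to show $w_0\to0$. If $f\ge C_2\sqrt n$, Theorem 2 gives $w_0\le y$. Otherwise $M=O(\sqrt n)$, and for $t\ge3$ Theorem 1 gives $w_0=O(n^{-1/2})$.

For $t=2$, the condition $y\to0$ means $f=o(\sqrt n)$. The hypothesis then gives $f_2=o(n)$. So $M=o(\sqrt n)$, and again $w_0\to0$.

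### Part (a) when $y_\infty>0$

Condition $(*)$ now holds. If $t\ge3$, then $f^3/n^2\ge y$, so $f/\sqrt n\to\infty$. If $t=2$, then either $f/\sqrt n\to\infty$, or $G=o(\sqrt n)$ while $f/\sqrt n$ is bounded away from zero.

Also $tU=\log n-\log y\le\log n+O(1)$. So (9) and (12) give, for every fixed $\mu\vdash r$,
$$\Gamma_{\mu[n]}=(1+o(1))\,\frac{d_\mu\,y^r}{r!}.\tag{22}$$

*Suppose $y_\infty=\infty$.* We have $\operatorname{fix}-1=\chi^{(n-1,1)}$ and
$$(\operatorname{fix}-1)^2=1+\chi^{(n-1,1)}+\chi^{(n-2,2)}+\chi^{(n-2,1,1)}.$$
By (22), $\operatorname{fix}(\pi_t)$ has mean $(1+o(1))y$ and variance $o(y^2)$, so it tends to infinity in probability. Under the uniform measure on the coset, the mean number of fixed points is bounded. Hence $\Delta\to1$. Also $\Delta_2\ge|\Gamma_{(n-1,1)}|\to\infty$ by (19).

*Suppose $0<y_\infty<\infty$.* In the notation of Proposition 4,
$$\log|\Gamma_\lambda|=L\Big(\log y-g\,\frac{tU}{\log n}\Big),\qquad\frac{tU}{\log n}\to1.$$
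Hence there is $r_1$ such that, for large $n$, we have $|\Gamma_\lambda|\le e^{-L}$ for every $\lambda$ of level greater than $r_1$. Otherwise we could extract a sequence with $r\to\infty$ and $g$ bounded above. By (20), the right side of (19) therefore tends to $0$ as $r_0\to\infty$, uniformly for large $n$.

Define
$$P_r(x)=\sum_{j=0}^r\frac{(-1)^j}{j!}\binom x{r-j}.$$
The sum $\sum_{\mu\vdash r}d_\mu\chi^{\mu/(1^j)}$ is $\binom rj$ times the regular character of $S_{r-j}$. So (8) gives the identity of [T1]:
$$\sum_{\mu\vdash r}\frac{d_\mu}{r!}\,\chi^{\mu[n]}=P_r(\operatorname{fix}).$$
Each irreducible character has $L^2$ norm at most $\sqrt2$ on the coset. Using (22), we conclude that
$$\lim_{r_0\to\infty}\ \limsup_{n\to\infty}\Big\|\rho-\sum_{r\le r_0}y_\infty^rP_r(\operatorname{fix})\Big\|_2=0.$$

On either coset, the factorial moments of $\operatorname{fix}$ of order at most $n-2$ equal $1$. So $\operatorname{fix}$ converges, in law and with all moments, to a Poisson variable $V$ of mean $1$. Moreover,
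$$\sum_{r\ge0}y_\infty^rP_r(V)=e^{-y_\infty}(1+y_\infty)^V.$$
The series converges in $L^2$, because its partial sums are dominated by $e^{y_\infty}(1+y_\infty)^V$. Its sum is the density of the Poisson law of mean $1+y_\infty$ with respect to the law of $V$. Therefore $\Delta\to D(y_\infty)$, and
$$\Delta_2^2\to\mathbb E\big[e^{-2y_\infty}(1+y_\infty)^{2V}\big]-1=e^{y_\infty^2}-1.$$

The uniform statement in (a) follows by passing to subsequences, since $D$ is continuous on the compact space $[0,\infty]$.

### Part (b)

Sufficiency is contained in (a). Conversely, suppose $\Delta(\sigma,2)\to0$. By (a), no subsequence has $f/\sqrt n\to\infty$, so $M=O(\sqrt n)$. By Theorem 1, (21) and $L\le r$, the coefficients $\Gamma_\lambda$ are bounded at each fixed level.

Let $\lambda$ be $(n-1,1)$ or $(n-2,2)$. The character $(\chi^\lambda)^2$ is contained in $\operatorname{fix}^4$, so it is a sum of boundedly many irreducible characters of level at most $4$. Hence $\chi^\lambda(\pi_2)$ has bounded second moment. Under the uniform measure on $\mathrm{Alt}_n$, the function $\chi^\lambda$ has bounded second moment and mean zero.

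By Cauchy–Schwarz, $|\Gamma_\lambda|=O(\sqrt{\Delta(\sigma,2)})\to0$. But
$$\Gamma_{(n-1,1)}=\frac{(f-1)^2}{n-1},\qquad\Gamma_{(n-2,2)}=\frac{\big(f(f-3)/2+f_2\big)^2}{n(n-3)/2}.$$
Hence $f=o(\sqrt n)$ and $f_2=o(n)$. ∎

## 5. Proof of Theorem 4

We prove the stronger inequality
$$n^{\downarrow k}\,\frac{|\chi^\lambda(\sigma)|}{d_\lambda}\le\prod_{\ell\ge2}\Big(2\ell\sum_j(2h_j)^\ell\Big)^{f_\ell}.\tag{23}$$
Recall that $n^{\downarrow k}\ge(n/e)^k$. The first bound of Theorem 4 then follows from $(h_j/n)^\ell\le2^{\ell-1}(A_j^\ell+B_j^\ell)$ and $\ell(4e)^\ell\le16^\ell$. The second follows from $\sum_jh_j^\ell\le nh_1^{\ell-1}$ and $2\ell(2e)^\ell\le120^{\ell-1}$ for $\ell\ge2$.

We use the Stanley–Féray character formula in the form [FS, Theorem 2]. For $\pi\in S_k\subseteq S_n$,
$$n^{\downarrow k}\,\frac{\chi^\lambda(\pi)}{d_\lambda}=\sum_{\substack{\tau_1,\tau_2\in S_k\\\tau_1\tau_2=\pi}}\operatorname{sgn}(\tau_1)\,N^\lambda(\tau_1,\tau_2).\tag{24}$$
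Here $N^\lambda(\tau_1,\tau_2)$ counts the maps from $\{1,\dots,k\}$ to the boxes of $\lambda$ whose column is constant on the cycles of $\tau_1$ and whose row is constant on the cycles of $\tau_2$.

A family of operators $c_u$ on a finite-dimensional Hilbert space is a *CAR family* if
$$c_uc_v+c_vc_u=0,\qquad c_uc_v^*+c_v^*c_u=\delta_{uv}.$$

**Lemma 6.** Let $(c_{ij})_{i\le p,\,j\le q}$ be a CAR family. The block matrix $\mathcal C=(c_{ij})$ has operator norm at most $\sqrt{p+q-1}$. The same bound holds after any set of entries is replaced by zero.

*Proof.* Every CAR family is a direct sum of copies of the standard one on $\bigwedge(\mathbb C^p\otimes\mathbb C^q)$. On that space, $E_{i'i}=\sum_jc_{i'j}^*c_{ij}$ is the action of the matrix unit $e_{i'i}\in\mathfrak{gl}_p$. The anticommutation relations give
$$\mathcal C\mathcal C^*=q-\sum_{i,i'}e_{ii'}\otimes E_{i'i}.$$

As a $\mathfrak{gl}_p$-module, the part of degree $m$ of the exterior algebra embeds in a sum of copies of $(\mathbb C^p)^{\otimes m}$. On $\mathbb C^p\otimes(\mathbb C^p)^{\otimes m}$, the displayed sum is the sum of the transpositions exchanging the first factor with each of the others. This is a Jucys–Murphy element. By Schur–Weyl duality, its eigenvalues are contents of boxes of diagrams with at most $p$ rows, so they are at least $1-p$. Thus $\mathcal C\mathcal C^*\le p+q-1$.

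For a set $I$ of entries, conjugation by the unitary $\prod_{u\in I}(1-2c_u^*c_u)$ changes the signs of exactly those entries. Averaging $\mathcal C$ with its conjugate replaces them by zero and does not increase the norm. ∎

**An operator model for the character.** Take a CAR family consisting of two operators $\mathsf a_u,\mathsf b_u$ for each box $u$ of the $\lambda_1'\times\lambda_1$ rectangle. Let $\Omega$ be a unit vector killed by all of them, and write $\langle W\rangle=\langle\Omega,W\Omega\rangle$. Put
$$\psi_u=\mathsf a_u+\mathsf b_u^*,\qquad\varphi_u=\mathsf a_u^*-\mathsf b_u.$$
All the operators $\psi_u,\varphi_v$ anticommute with one another. Each of $(\psi_u/\sqrt2)$ and $(\varphi_u/\sqrt2)$ is a CAR family. We have
$$\langle\psi_{u_1}\varphi_{v_1}\cdots\psi_{u_k}\varphi_{v_k}\rangle=\det(\delta_{u_sv_{s'}})_{s,s'\le k}.\tag{25}$$
Indeed, both sides are alternating in the $u_s$ and in the $v_s$. Both vanish unless the two sets of boxes coincide. Both equal $1$ when $v_s=u_s$ for all $s$ and these boxes are distinct.

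From now on, replace $\psi_u$ and $\varphi_u$ by zero for $u\notin\lambda$. Define
$$W_\ell=\sum_{i_1,j_1,\dots,i_\ell,j_\ell}\psi_{i_1j_1}\varphi_{i_2j_1}\,\psi_{i_2j_2}\varphi_{i_3j_2}\cdots\psi_{i_\ell j_\ell}\varphi_{i_1j_\ell}.$$
Let $\pi\in S_k$ be the restriction of $\sigma$ to its support. Then
$$\prod_{\ell\ge2}W_\ell^{f_\ell}=\sum_{i_1,j_1,\dots,i_k,j_k}\ \prod_{s=1}^k\psi_{i_sj_s}\varphi_{i_{\pi(s)}j_s}.$$

Apply (25). The term of the determinant indexed by $\tau\in S_k$ requires $j_{\tau(s)}=j_s$ and $i_{\tau(s)}=i_{\pi(s)}$ for all $s$. Summed over all indices, it contributes $\operatorname{sgn}(\tau)N^\lambda(\tau^{-1},\tau\pi^{-1})$. By (24) applied to $\pi^{-1}$, which is conjugate to $\pi$,
$$n^{\downarrow k}\,\frac{\chi^\lambda(\sigma)}{d_\lambda}=\Big\langle\prod_{\ell\ge2}W_\ell^{f_\ell}\Big\rangle.\tag{26}$$

**The norm of $W_\ell$.** For $m\le\delta$, let $\Psi_m$ be the block matrix with $(i,j)$ entry $\psi_{ij}$, and let $\Phi_m$ be the block matrix with $(j,i)$ entry $\varphi_{ij}$, both restricted to $i,j\ge m$. The boxes of $\lambda$ with $i,j\ge m$ lie in a $p\times q$ rectangle with $p+q-1=h_m$. By Lemma 6,
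$$\|\Psi_m\|,\ \|\Phi_m\|\le\sqrt{2h_m}.$$

Group the terms of $W_\ell$ according to the minimum $m$ of the sequence $(i_1,j_1,\dots,i_\ell,j_\ell)$ and the first of the $2\ell$ positions at which it is attained. Only $m\le\delta$ contributes. Within a group, the indices before that position range over values greater than $m$, and those after it range over values at least $m$.

Rotate each product cyclically so that it starts at the distinguished index. By anticommutativity, this changes all terms of the group by the same sign. The sum of the group is therefore, up to sign, the $(m,m)$ entry of a product of $2\ell$ block matrices, each a submatrix of $\Psi_m$ or $\Phi_m$. Its norm is at most $(2h_m)^\ell$. Hence
$$\|W_\ell\|\le2\ell\sum_{m\le\delta}(2h_m)^\ell.$$
Together with (26), this proves (23) and Theorem 4. ∎
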